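\documentclass[oneside, a4paper]{amsart}
\usepackage[a4paper, width=15cm, height=24cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{corollary}[defi]{Corollary}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}

\title{Guichard nets and closed conformally flat hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{11cm}\small
\textbf{Abstract.} A conformally flat hypersurface of $\R^4$ can have three distinct principal curvatures, and Ribaucour transformations produce many local examples. We prove that a closed hypersurface has no such point. Thus every closed conformally flat hypersurface of $\R^4$ is a channel hypersurface and is conformally equivalent to a classical Schottky manifold. This settles the dimension left open by the theorems of do Carmo--Dajczer--Mercuri and Pinkall. We also show that, for every $n\geq 3$, some classical Schottky manifolds admit no conformal immersion into $\R^{n+1}$.
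\end{minipage}
\end{center}

\section{Introduction}

\noindent By a classical theorem of Cartan \cite{cartan}, a hypersurface of dimension $n\geq4$ in Euclidean space is conformally flat if and only if it is a \emph{channel hypersurface}: away from its umbilics, it envelops a 1-parameter family of spheres. In dimension three there is a second class, the \emph{generic} conformally flat hypersurfaces, which have three distinct principal curvatures. Their curvature lines form special triply orthogonal systems, called \emph{Guichard nets} \cite{hj_guichard, hj_book}. They have an extensive local theory \cite{hj_suyama, santos_tojeiro, suyama, suyama_sphere}, which includes a Ribaucour transformation \cite{canevari_tojeiro}.

The same objects guide part of the discrete theory. R\"orig and Szewieczek \cite{rs} describe all envelopes of a discrete Ribaucour sphere congruence, decide when two of them are channel surfaces, and assemble envelopes into triply orthogonal systems. In \cite{hj_szewieczek} these methods are developed into a theory of discrete cyclic systems, with three-dimensional conformally flat hypersurfaces as a stated goal.

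\medskip

\noindent All of these constructions are local. The global theory of smooth conformally flat hypersurfaces has so far required $n\geq4$, because it starts from Cartan's theorem. In these dimensions, do Carmo, Dajczer and Mercuri \cite{cdm} showed that a closed conformally flat hypersurface is a sphere with handles, and Pinkall \cite{pinkall} proved that it is conformally equivalent to a classical Schottky manifold.

For $n=3$, the question of which conformally flat manifolds occur as hypersurfaces is taken up in Suyama's work \cite{suyama}. The Chern--Simons invariant \cite{chern_simons} excludes some of them, such as $\R P^3$, and compact hypersurfaces that are generic at every point are studied in \cite{ji_li}. In general, however, generic regions may border on channel regions and on umbilics, along sets about which nothing is known a priori. As far as we know, it has remained open whether a closed conformally flat hypersurface can have generic points, and what its topology can be.

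\medskip

\noindent We answer both questions. A closed conformally flat hypersurface of $\R^4$ has no generic point (Theorem~\ref{thm_channel}). Thus Cartan's theorem, which fails locally in dimension three, holds there globally. It follows that the hypersurface is a classical Schottky manifold (Theorem~\ref{thm_schottky}). The closed 3-manifolds that occur are exactly $\Sp^3$ and the connected sums of $\Sp^2$-bundles over $\Sp^1$ (Corollary~\ref{cor_topology}). No analyticity, orientability or embeddedness is assumed.

\medskip

\noindent Section~\ref{sec_prel} fixes the notation and recalls the Guichard net of a generic hypersurface. The new ingredient is a divergence identity for Guichard nets (Proposition~\ref{prop_identity}), which we prove in Section~\ref{sec_guichard}. On the generic set of a hypersurface it yields a vector field with negative divergence. This field may blow up where principal curvatures come together, but a one-sided estimate shows that there is no inward flux there.

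In Section~\ref{sec_closed} we determine the conformal type of closed channel hypersurfaces. For $n\geq4$ the result is Pinkall's, and we give a proof that covers all $n\geq3$.

Section~\ref{sec_hopf} turns to the converse question, recorded in \cite[\S13.1]{chen}, whether every classical Schottky manifold admits a conformal immersion as a hypersurface. The answer is negative in every dimension (Theorem~\ref{thm_hopf}).

\section{Preliminaries}\label{sec_prel}

\noindent Manifolds are connected, have no boundary unless stated otherwise, and need not be orientable. A \emph{hypersurface} is a $C^\infty$ immersion $f:M^n\to\R^{n+1}$ with $n\geq3$. It is \emph{closed} if $M$ is compact, and \emph{conformally flat} if the induced metric $g$ is locally conformal to a flat metric. For a local unit normal $\nu$ we write $d\nu=-df\circ A$ and denote the principal curvatures by $k_1\leq\dots\leq k_n$.

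Conformal flatness and the multiplicities of the principal curvatures do not change under conformal changes of the ambient metric. Our theorems therefore hold in $\Sp^{n+1}$ and in hyperbolic space as well. For background on M\"obius geometry we refer to \cite{hj_book}.

\begin{defi}
A hypersurface is a \emph{channel hypersurface} if at each point at least $n-1$ principal curvatures coincide. For $n=3$, the open set $\{k_1<k_2<k_3\}$ is called the \emph{generic set}.
\end{defi}

\noindent Since umbilics are allowed, these are also known as branched channel hypersurfaces.

\subsection{Guichard nets}
Let $g=\sum l_i^2\,dx_i^2$, $l_i>0$, be a Riemannian metric in orthogonal coordinates $(x_1,x_2,x_3)$, and put $e_i:=\partial_i/l_i$. In this subsection $\{i,j,m\}=\{1,2,3\}$. We set
\begin{equation}\label{eq_kappa}
h_{ij}:=\frac{\partial_i l_j}{l_i},\qquad
\kappa_{ij}:=-g(\nabla_{e_j}e_j,e_i)=e_i(\log l_j)=\frac{h_{ij}}{l_j}.
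\end{equation}
The sectional curvatures of the coordinate planes are given by Lam\'e's formula
\begin{equation}\label{eq_lame}
\partial_ih_{ij}+\partial_jh_{ji}=-l_il_jK_{ij}-h_{mi}h_{mj}.
\end{equation}

\begin{defi}
The coordinates form a \emph{Guichard net} if $l_1^2+l_3^2=l_2^2$.
\end{defi}

\noindent The next lemma is due to Cartan and Hertrich-Jeromin \cite{cartan, hj_guichard}. We include a proof, since we need the exact normalization.

\begin{lem}\label{lem_coordinates}
Let $f:M^3\to\R^4$ be conformally flat and put $a:=k_2-k_1$, $b:=k_3-k_2$. Around each generic point there is a Guichard net with $Ae_i=k_ie_i$ and
\begin{equation}\label{eq_l}
l_1^{-2}=a(a+b),\qquad l_2^{-2}=ab,\qquad l_3^{-2}=b(a+b).
\end{equation}
Moreover,
\begin{equation}\label{eq_bound}
|k_i-k_j|\,|\kappa_{ij}|\leq|\nabla A|.
\end{equation}
\end{lem}

\begin{proof}
Choose a smooth orthonormal frame with $Ae_i=k_ie_i$, put $\kappa_{ij}:=-g(\nabla_{e_j}e_j,e_i)$, and define $l_i$ by \eqref{eq_l}. Suppose that $B$ is a Codazzi tensor with $Be_i=B_ie_i$. The total symmetry of $g((\nabla_{\cdot} B)\cdot,\cdot)$ means that
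\begin{equation}\label{eq_codazzi}
e_i(B_j)=(B_i-B_j)\kappa_{ij}
\end{equation}
and that $t_B:=(B_j-B_m)\,g(\nabla_{e_i}e_j,e_m)$ does not depend on the order of the indices. For $B=A$, equation \eqref{eq_codazzi} gives \eqref{eq_bound}, because $e_i(k_j)=g((\nabla_{e_i}A)e_j,e_j)$.

Since $g$ is conformally flat, its Schouten tensor $P$ is also a Codazzi tensor. By the Gauss equation, $Pe_j=P_je_j$ with
\[
2P_j=k_jk_i+k_jk_m-k_ik_m,\qquad P_j-P_m=k_i(k_j-k_m).
\]
Hence $t_P=k_it_A$ for all three values of $i$, which forces $t_A=0$. Therefore
\[
[e_i,e_j]=\kappa_{ji}e_i-\kappa_{ij}e_j.
\]
Comparing \eqref{eq_codazzi} for $A$ and $P$, we obtain $e_i(P_j)=k_me_i(k_j)$, that is,
\[
(k_i-k_m)\,e_i(k_j)+(k_j-k_m)\,e_i(k_i)+(k_j-k_i)\,e_i(k_m)=0.
\]
For $D_j:=(k_j-k_i)(k_j-k_m)=\pm l_j^{-2}$ this yields
\[
e_i(D_j)=2(k_j-k_m)\,e_i(k_j)=-2D_j\kappa_{ij}.
\]
Thus $e_i(\log l_j)=\kappa_{ij}$, so the fields $l_ie_i$ commute and are coordinate fields. The Guichard condition follows from \eqref{eq_l}.
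\end{proof}

\subsection{Classical Schottky manifolds}
By Liouville's theorem, a conformal map between connected open subsets of $\Sp^n$, $n\geq3$, is the restriction of a M\"obius transformation. Consequently, a simply connected conformally flat manifold has a \emph{developing map}, that is, a conformal local diffeomorphism to $\Sp^n$ \cite{kuiper}. We allow M\"obius transformations to reverse orientation.

\begin{defi}
Let $B_1,B_1',\dots,B_r,B_r'\subset\Sp^n$, $r\geq0$, be open round balls with disjoint closures, and let $\gamma_j$ be M\"obius transformations with $\gamma_j(\Sp^n\setminus\overline{B_j})=B_j'$. Remove the balls and identify $\partial B_j$ with $\partial B_j'$ by $\gamma_j$. The resulting conformally flat manifold is a \emph{classical Schottky manifold}.
\end{defi}

\noindent It is $\Sp^n$ if $r=0$, and otherwise a connected sum of $r$ bundles over $\Sp^1$ with fibre $\Sp^{n-1}$.

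\section{Guichard nets in the large}\label{sec_guichard}

\noindent We combine the three equations \eqref{eq_lame} with weights for which all mixed products of the coefficients $h_{ij}$ cancel. The general strategy, a divergence formula on the set of simple principal curvatures followed by a cut-off, was used by de Almeida and Brito \cite{almeida_brito} for hypersurfaces of constant mean and scalar curvature.

\subsection{A divergence identity}
For a Guichard net in an arbitrary Riemannian 3-manifold we write
\[
(l_1,l_2,l_3)=l\,(c,1,s),\qquad c=\cos\varphi,\quad s=\sin\varphi,\quad 0<\varphi<\tfrac\pi2,
\]
and define
\[
u:=\log l,\qquad \theta:=\tfrac\pi4-\varphi,\qquad p:=s+\theta c,\qquad q:=c-\theta s.
\]
Then
\begin{equation}\label{eq_dp}
dp=-\theta s\,d\varphi,\qquad dq=-\theta c\,d\varphi.
\end{equation}
As functions of $\varphi\in[0,\frac\pi2]$, both $p$ and $q$ decrease up to $\frac\pi4$ and increase afterwards. Their values at the end points are $\frac\pi4$ and $1$. Hence
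\begin{equation}\label{eq_pq}
\tfrac1{\sqrt2}\leq p,q\leq1.
\end{equation}
Since $\theta(c^2-s^2)=\theta\sin2\theta\geq0$, we also have
\[
W:=sc+\theta(c^2-s^2)=pc-\theta s^2=qs+\theta c^2>0.
\]

\begin{prop}\label{prop_identity}
For any Guichard net, the functions
\[
Y_1:=\frac{p\,h_{12}-h_{13}}{l},\qquad Y_2:=\frac{p\,h_{21}+q\,h_{23}}{l},\qquad Y_3:=\frac{q\,h_{32}-h_{31}}{l}
\]
satisfy
\begin{equation}\label{eq_identity}
l\sum_i\partial_iY_i=-l^2\big(pc\,K_{12}+qs\,K_{23}-sc\,K_{13}\big)-W\big(h_{12}^2+h_{21}^2+h_{23}^2+h_{32}^2\big).
\end{equation}
\end{prop}

\begin{proof}
The terms of $l\sum\partial_iY_i$ that contain derivatives of the $h_{ij}$ are
\[
p\,(\partial_1h_{12}+\partial_2h_{21})+q\,(\partial_2h_{23}+\partial_3h_{32})-(\partial_1h_{13}+\partial_3h_{31}).
\]
By \eqref{eq_lame}, the left-hand side of \eqref{eq_identity} therefore equals the curvature term on the right plus $Q_1+Q_2+Q_3$, where
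\begin{align*}
Q_1&=(\partial_1p-p\,\partial_1u)\,h_{12}+(\partial_1u)\,h_{13}-q\,h_{12}h_{13},\\
Q_2&=(\partial_2p-p\,\partial_2u)\,h_{21}+(\partial_2q-q\,\partial_2u)\,h_{23}+h_{21}h_{23},\\
Q_3&=(\partial_3q-q\,\partial_3u)\,h_{32}+(\partial_3u)\,h_{31}-p\,h_{31}h_{32}.
\end{align*}
The definition of the $h_{ij}$ gives
\begin{align*}
\partial_1u&=c\,h_{12}, & \partial_2u&=c\,h_{21}+s\,h_{23}, & \partial_3u&=s\,h_{32},\\
\partial_1\varphi&=h_{13}-s\,h_{12}, & \partial_2\varphi&=c\,h_{23}-s\,h_{21}, & \partial_3\varphi&=c\,h_{32}-h_{31}.
\end{align*}
Inserting these and \eqref{eq_dp}, we find
\begin{align*}
Q_1&=-(pc-\theta s^2)\,h_{12}^2+(c-\theta s-q)\,h_{12}h_{13},\\
Q_2&=-(pc-\theta s^2)\,h_{21}^2-(qs+\theta c^2)\,h_{23}^2+(1-ps-qc)\,h_{21}h_{23},\\
Q_3&=-(qs+\theta c^2)\,h_{32}^2+(s+\theta c-p)\,h_{31}h_{32}.
\end{align*}
The three mixed coefficients vanish, and each square has the coefficient $-W$.
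\end{proof}

\begin{remark*}
For the cylinder over a surface of curvature $-1$ we have $l=1$ and $\partial_2\varphi=0$. Then \eqref{eq_identity} is the sine-Gordon equation $\partial_1^2\varphi-\partial_3^2\varphi=\sin\varphi\cos\varphi$, which underlies Hilbert's theorem on the hyperbolic plane.
\end{remark*}

\subsection{A vector field on the generic set}
Now let $f:M^3\to\R^4$ be conformally flat, with generic set $U$. For the Guichard nets of Lemma~\ref{lem_coordinates} we have
\[
c^2=\frac{b}{a+b},\qquad s^2=\frac{a}{a+b},\qquad u=-\tfrac12\log(ab).
\]
We consider the vector field $X:=(l_1l_2l_3)^{-1}\sum Y_i\,\partial_i$. By \eqref{eq_kappa} and $l^{-2}=(a+b)^2s^2c^2$,
\begin{equation}\label{eq_X}
X=(a+b)^2sc\,\Big(c\,(p\kappa_{12}-s\kappa_{13})\,e_1+(pc\,\kappa_{21}+qs\,\kappa_{23})\,e_2+s\,(q\kappa_{32}-c\kappa_{31})\,e_3\Big).
\end{equation}
The vectors $\kappa_{ij}e_i$ do not depend on the signs of the frame vectors. Reversing the normal interchanges the indices $1$ and $3$ and replaces $(a,b,c,s,\theta,p,q)$ by $(b,a,s,c,-\theta,q,p)$, which leaves \eqref{eq_X} unchanged. Thus $X$ and $u$ are well defined and smooth on all of $U$.

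\begin{lem}\label{lem_div}
On the generic set, $\dv X\leq-\frac13(ab)^2$.
\end{lem}

\begin{proof}
Since $\dv X=(l^3sc)^{-1}\sum\partial_iY_i$ and $W>0$, Proposition~\ref{prop_identity} gives $\dv X\leq-ab\,G$, where
\[
G:=K_{12}+K_{23}-K_{13}+\theta\Big(\frac cs\,K_{12}-\frac sc\,K_{23}\Big).
\]
With $k:=k_2$, the Gauss equation reads
\[
K_{12}=k(k-a),\qquad K_{23}=k(k+b),\qquad K_{13}=(k-a)(k+b).
\]
Using $c/s=\sqrt{b/a}$, we obtain
\[
G=k^2+ab+\theta\,\frac{(b-a)k^2-2abk}{\sqrt{ab}}
=\big(k-\theta\sqrt{ab}\big)^2+(1-\theta^2)\,ab+\frac{\theta(b-a)}{\sqrt{ab}}\,k^2.
\]
Here $\theta(b-a)=(a+b)\,\theta(c^2-s^2)\geq0$ and $1-\theta^2>1-\frac{\pi^2}{16}>\frac13$.
\end{proof}

\noindent The function $u$ tends to $+\infty$ at the boundary of $U$, so $\grad u$ points towards this boundary. Neither $X$ nor $\grad u$ need be bounded. Their inner product, however, is bounded from below:

\begin{lem}\label{lem_flux}
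On the generic set, $g(X,\grad u)\geq-3\,|\nabla A|^2$.
\end{lem}

\begin{proof}
We have $\grad u=\kappa_{12}e_1+t\,e_2+\kappa_{32}e_3$ with $t:=c^2\kappa_{21}+s^2\kappa_{23}$. By \eqref{eq_X},
\[
g(X,\grad u)=(a+b)^2sc\,(T_1+T_2+T_3),
\]
where
\[
T_1=c\,\kappa_{12}(p\kappa_{12}-s\kappa_{13}),\qquad
T_2=t\,(pc\,\kappa_{21}+qs\,\kappa_{23}),\qquad
T_3=s\,\kappa_{32}(q\kappa_{32}-c\kappa_{31}).
\]
For $\alpha\geq\frac14$ and all real $x,\beta$ we have $x(\alpha x+\beta)\geq-\beta^2$. Together with \eqref{eq_pq}, this gives
\[
T_1\geq-\kappa_{13}^2,\qquad T_3\geq-\kappa_{31}^2.
\]
To estimate $T_2$ at a given point, we choose the normal so that $a\leq b$ there, that is, $s\leq c$. Eliminating $\kappa_{21}$,
\[
T_2=t\,\Big(\frac pc\,t+\Big(qs-\frac{ps^2}{c}\Big)\kappa_{23}\Big).
\]
Both $qs$ and $ps^2/c$ lie in $[0,1]$, and $p/c\geq\frac14$. Hence $T_2\geq-\kappa_{23}^2$.

Finally, \eqref{eq_bound} and $b\geq\frac12(a+b)$ imply
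\[
(a+b)^2\big(\kappa_{13}^2+\kappa_{31}^2+\kappa_{23}^2\big)\leq(1+1+4)\,|\nabla A|^2.
\]
The claim follows since $sc\leq\frac12$.
\end{proof}

\subsection{Generic regions do not close up}
The two estimates contradict each other on a relatively compact component of the generic set, whatever its boundary looks like.

\begin{theorem}\label{thm_channel}
Let $f:M^3\to\R^4$ be a conformally flat hypersurface. Then no connected component of its generic set has compact closure in $M$. In particular, every closed conformally flat hypersurface of $\R^4$ is a channel hypersurface.
\end{theorem}

\begin{proof}
Suppose that a component $U_0$ has compact closure, and let $C$ be the maximum of $|\nabla A|^2$ on $\overline{U_0}$. The function $ab$ is continuous on $M$ and vanishes on $\overline{U_0}\setminus U_0$. Hence the sublevel sets of $u:U_0\to\R$ are compact.

Choose a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,0]$, $\chi=0$ on $[1,\infty)$ and $-2\leq\chi'\leq0$. For $j\in\mathbb N$, the field $\chi(u-j)X$ has compact support in $U_0$. The integral of its divergence with respect to the Riemannian measure therefore vanishes. By Lemmas~\ref{lem_div} and~\ref{lem_flux},
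\begin{align*}
\frac13\int_{U_0}\chi(u-j)\,(ab)^2
&\leq-\int_{U_0}\chi(u-j)\dv X
=\int_{U_0}\chi'(u-j)\,g(X,\grad u)\\
&\leq6C\,\vol\{x\in U_0: j<u(x)<j+1\}.
\end{align*}
The sets on the right are pairwise disjoint and $U_0$ has finite volume. So the right-hand side tends to $0$ as $j\to\infty$. The left-hand side tends to $\frac13\int_{U_0}(ab)^2>0$, a contradiction.
\end{proof}

\noindent Envelopes of sphere congruences, and Ribaucour transforms in particular, are smooth maps that need not be immersions. For a closed conformally flat envelope with generic points, singularities cannot be avoided:

\begin{corollary}
Let $M^3$ be closed and let $f:M\to\R^4$ be a smooth map that is conformally flat on the open set where it is an immersion. Then the closure of every component of the generic set contains a singular point of $f$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm_channel} to the components of the regular set.
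\end{proof}

\section{Closed channel hypersurfaces}\label{sec_closed}

\noindent In this section $f:M^n\to\R^{n+1}$, $n\geq3$, is a closed channel hypersurface. On the open set $V$ of non-umbilic points, let $k$ be the multiple and $k+\mu$ the simple principal curvature. The distribution $D:=\ker(A-k)$ is smooth on $V$ and has rank $n-1$. The function $|\mu|=k_n-k_1$ is continuous on $M$ and vanishes exactly outside $V$.

\subsection{Spherical leaves}
We begin with the familiar description of the non-umbilic part (cf.\,\cite{cdm, pinkall}).

\begin{lem}\label{lem_leaves}
The distribution $D$ is integrable. Each leaf is mapped diffeomorphically onto a round $(n-1)$-sphere, along which $f$ is tangent to a fixed hypersphere or hyperplane. Each leaf lies in the interior of a \emph{band} $\Sp^{n-1}\times[-1,1]\subset V$ whose slices are leaves.
\end{lem}

\begin{proof}
We use the light cone model $\R^{n+2,1}=\R^{n+1}\oplus_\perp\operatorname{span}\{\mathfrak o,\mathfrak q\}$, where $\mathfrak o$ and $\mathfrak q$ are null and $\ip{\mathfrak o,\mathfrak q}=-1$. The points of $f$ and the curvature spheres belonging to $k$ are represented by
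\[
\mathfrak f:=\mathfrak o+f+\tfrac12|f|^2\mathfrak q,\qquad \mathfrak s:=\nu+\ip{f,\nu}\mathfrak q+k\,\mathfrak f.
\]
They satisfy $\ip{\mathfrak s,\mathfrak s}=1$, $\ip{\mathfrak f,\mathfrak s}=0$ and $d\mathfrak s=d\mathfrak f\circ(k-A)+dk\,\mathfrak f$.

For orthonormal sections $Z,Z'$ of $D$, the Codazzi equation gives
\[
Z(k)=g((\nabla_ZA)Z',Z')=g((\nabla_{Z'}A)Z,Z')=0.
\]
Thus $d\mathfrak s$ vanishes on $D$. For a unit field $e\perp D$, the vector $d\mathfrak s(e)=-\mu\,d\mathfrak f(e)+e(k)\mathfrak f$ is spacelike of length $|\mu|$. So $D=\ker d\mathfrak s$ is integrable, and locally $\mathfrak s=\sigma\circ\tau$ for a unit speed curve $\sigma$ and a function $\tau$ with $d\tau(e)=\mu$. We have
\[
\sigma'=-d\mathfrak f(e)+\mu^{-1}e(k)\,\mathfrak f,\qquad \ip{\mathfrak f,\sigma}=\ip{\mathfrak f,\sigma'}=0.
\]
Differentiating the last equation along $e$ yields $\mu\,\ip{\mathfrak f,\sigma''}=1$.

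Along a leaf $L$, the vectors $\sigma,\sigma',\sigma''$ are constant, up to the signs that come from the choice of $\nu$ and $e$. Since $\mathfrak f$ is bounded, $|\mu|$ is bounded away from zero on $L$. Hence $L$ lies in a compact subset of $V$ and is therefore complete.

Moreover, $f$ is tangent to $\sigma$ along $L$, and $f(L)$ lies in the intersection of the orthogonal hyperspheres $\sigma$ and $\sigma'$. This intersection is an $(n-1)$-sphere or an $(n-1)$-plane. By completeness, $f|_L$ is a covering of it, and hence a diffeomorphism. A plane is impossible because $f$ is bounded. Thus $L$ is compact and simply connected, and Reeb's local stability theorem provides the band.
\end{proof}

\subsection{The conformal type}
The set $V$ may have infinitely many components. To disregard all but finitely many of them, we use the conformally invariant energy
\[
\mathcal E:=\int(k_n-k_1)^n
\]
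of a hypersurface. The following Morse-theoretic argument is of the type used in \cite{onti_vlachos, shiohama_xu}.

\begin{lem}\label{lem_gap}
Any closed hypersurface with $\mathcal E<\varepsilon:=\frac12\vol(\Sp^n)$ is simply connected.
\end{lem}

\begin{proof}
On the set where $k_1<0<k_n$ we have $|\det A|\leq(k_n-k_1)^n$. By the area formula, the normal lines at the points of this set fill a subset of $\R P^n$ of measure at most $\mathcal E<\vol(\R P^n)$. By Sard's theorem, we can choose a direction outside this subset whose height function is a Morse function. Its critical points all have index $0$ or $n$. So the manifold is homotopy equivalent to a connected cell complex without 1-cells.
\end{proof}

\begin{prop}\label{prop_cut}
There are finitely many leaves that cut $M$ into simply connected pieces.
\end{prop}

\begin{proof}
Choose a compact set $K\subset V$ such that the energy of $M\setminus K$ is less than $\varepsilon/2$. Cover $K$ by the interiors of finitely many bands, and cut $M$ along their boundary leaves. Distinct leaves are disjoint, so we obtain finitely many compact pieces bounded by leaves.

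A piece whose interior meets one of the bands is contained in that band. It is then a product of $\Sp^{n-1}$ with an interval, and hence simply connected.

Any other piece $N$ has energy less than $\varepsilon/2$. We regard $f$ as a map into $\Sp^{n+1}$ and close up $N$ as follows. Let $L$ be a boundary leaf and $\Sigma$ the hypersphere tangent to $f$ along $L$. A collar of $L$ in $N$ is the normal graph of a function $h$ over a one-sided collar of $f(L)$ in $\Sigma$, and both $h$ and $dh$ vanish along $f(L)$. Let $d$ be the distance from $f(L)$ in $\Sigma$. Fix a smooth function $\psi$ that vanishes near $0$ and equals $1$ on $[1,\infty)$, and replace $h$ by $\psi(d/\delta)\,h$.

These functions are bounded in $C^2$ as $\delta\to0$, and they differ from $h$ only on a set of volume $O(\delta)$. So the energy changes by $O(\delta)$. The modified hypersurface lies in $\Sigma$ near $L$, and we attach the ball of $\Sigma$ on the other side of $f(L)$. This adds no energy.

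Doing this at every boundary leaf with $\delta$ small, we obtain a smooth closed hypersurface with $\mathcal E<\varepsilon$. We project it stereographically from a point outside its image. By Lemma~\ref{lem_gap} it is simply connected. Since $N$ arises from it by removing disjoint balls and $n\geq3$, the piece $N$ is simply connected as well.
\end{proof}

\noindent Together with Theorem~\ref{thm_channel}, this determines the conformal structure:

\begin{theorem}\label{thm_schottky}
Every closed conformally flat hypersurface of $\R^{n+1}$, $n\geq3$, is conformally equivalent to a classical Schottky manifold.
\end{theorem}

\begin{proof}
The hypersurface is a channel hypersurface, by Theorem~\ref{thm_channel} if $n=3$ and by Cartan's theorem if $n\geq4$. Consider the graph whose vertices are the pieces of Proposition~\ref{prop_cut} and whose edges are the cutting leaves. Regluing the pieces along a maximal tree gives a compact simply connected manifold $N$. It has $2r$ boundary leaves, which are identified in pairs in $M$.

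A leaf is totally umbilic in $\R^{n+1}$, hence in $M$, and this property is conformally invariant. The developing map of $N$ therefore maps each boundary leaf onto a round $(n-1)$-sphere in $\Sp^n$, by a covering and thus by a diffeomorphism. It embeds a collar on one side of this sphere.

We attach to each boundary leaf the round ball on the other side. The developing map extends to a local diffeomorphism from the resulting closed manifold to $\Sp^n$, and this must be a diffeomorphism. Hence $N$ is conformally the complement of $2r$ open round balls $B_j,B_j'$ with disjoint closures.

Each identification $\partial B_j\to\partial B_j'$ extends to a conformal map of two-sided neighbourhoods, since both spheres come from the same leaf of $M$. This map takes the outer side of $\partial B_j$ into $B_j'$. By Liouville's theorem it is a M\"obius transformation $\gamma_j$, and $\gamma_j(\Sp^n\setminus\overline{B_j})=B_j'$.
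\end{proof}

\begin{corollary}\label{cor_topology}
A closed 3-manifold admits an immersion into $\R^4$ with conformally flat induced metric if and only if it is diffeomorphic to $\Sp^3$ or to a connected sum of $\Sp^2$-bundles over $\Sp^1$.
\end{corollary}

\begin{proof}
Only the existence remains to be shown. A hypersurface of revolution about a line has a metric $dt^2+r(t)^2g_{\Sp^2}$, which is conformally flat. Take a 3-sphere of revolution about a vertical axis that is flat near its poles. Choose its profile to contain three horizontal segments, lying above one another and traversed in alternating directions. They sweep out three parallel flat regions.

From two of these regions remove small balls that lie vertically above each other. Join the boundaries by a neck of revolution about the line through their centres, with a profile that is horizontal near both ends. Self-intersections are allowed, and the result is again conformally flat. The new handle is orientable if the normals of the two regions are opposite, and non-orientable if they agree. Both cases are available, and the step can be repeated any number of times.
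\end{proof}

\noindent In particular, the fundamental group of a closed conformally flat hypersurface of $\R^4$ is free. So no flat conformal structure on a closed aspherical 3-manifold is induced by an immersion into $\R^4$. This applies, for example, to hyperbolic manifolds and to circle bundles over surfaces of positive genus.

\section{Hopf manifolds as hypersurfaces}\label{sec_hopf}

\noindent As an application of the spherical leaves, we show that the converse of Theorem~\ref{thm_schottky} fails. For $\rho>1$ and $R\in O(n)$, $n\geq3$, let $\gamma(x):=\rho Rx$. The \emph{Hopf manifold}
\[
H(\rho,R):=(\R^n\setminus\{0\})/\langle\gamma\rangle
\]
is a classical Schottky manifold with $r=1$. A conformal immersion of it is a $\gamma$-invariant map $f:\R^n\setminus\{0\}\to\R^{n+1}$ with $|df(v)|=\lambda|v|$ for a positive function $\lambda$. Invariance gives $\lambda\circ\gamma=\lambda/\rho$. In particular, $f$ is bounded and $|x|\lambda(x)$ lies between two positive constants.

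\subsection{A two-point inequality}
We test an extremum of a conformal factor against the Gauss equation, in the spirit of Moore's non-immersion results \cite{moore}.

\begin{lem}\label{lem_two_point}
For all $x,y\in\R^n\setminus\{0\}$,
\begin{equation}\label{eq_two_point}
|f(x)-f(y)|^2\leq\lambda(x)\lambda(y)\,|x-y|^2.
\end{equation}
\end{lem}

\begin{proof}
Fix $y$, introduce the coordinate $z:=(x-y)/|x-y|^2$, and put
\[
w(z):=\frac{|f(x)-f(y)|^2}{\lambda(x)\,|x-y|^2}.
\]
This function is smooth except at the two points that correspond to $x=0$ and $x=\infty$, where it extends continuously by $0$. Moreover, $w\to\lambda(y)$ as $z\to\infty$. Where $w>0$, the metric $w^{-2}|dz|^2$ is induced by the hypersurface $(f-f(y))/|f-f(y)|^2$.

Suppose that $w(z_0)>\lambda(y)$. Choose a closed ball around $z_0$ on whose boundary $w<w(z_0)$. For small $\delta>0$, the function $w+\delta|z|^2$ attains its maximum over this ball at an interior point with $w>0$. The Hessian of $w$ is negative definite there.

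On the plane spanned by Euclidean orthonormal vectors $v,v'$, the metric $w^{-2}|dz|^2$ has the sectional curvature
\[
w\,(\partial_v^2w+\partial_{v'}^2w)-|dw|^2.
\]
So all sectional curvatures are negative at this point. But among $n\geq3$ principal curvatures, two have a non-negative product. This contradicts the Gauss equation. Hence $w\leq\lambda(y)$.
\end{proof}

\subsection{A bound for the twist}
Along a leaf, \eqref{eq_two_point} is an equality. This bounds the operator norm of $R-\id$ in terms of $\rho$.

\begin{theorem}\label{thm_hopf}
If $H(\rho,R)$ admits a conformal immersion into $\R^{n+1}$, $n\geq3$, then
\[
\|R-\id\|\leq\frac{(\rho-1)^2}{2\rho}.
\]
In particular, in every dimension $n\geq3$ there are classical Schottky manifolds diffeomorphic to $\Sp^1\times\Sp^{n-1}$ that admit no conformal immersion into $\R^{n+1}$.
\end{theorem}

\begin{proof}
The immersion is a channel hypersurface, by Theorem~\ref{thm_channel} or by Cartan's theorem. Since $H(\rho,R)$ is not simply connected, one of the leaves in Proposition~\ref{prop_cut} is non-separating. It lifts to a round sphere $L\subset\R^n\setminus\{0\}$. The leaf is not null-homologous modulo $2$, so $L$ encloses the origin.

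By Lemma~\ref{lem_leaves}, $f|_L$ is a conformal diffeomorphism between round spheres of dimension at least two. It is therefore a M\"obius map, and equality holds in \eqref{eq_two_point} for $x,y\in L$. We now apply \eqref{eq_two_point} to the pair $(x,\gamma y)$. Since $f(\gamma y)=f(y)$ and $\lambda(\gamma y)=\lambda(y)/\rho$, we obtain $\rho\,|x-y|^2\leq|x-\rho Ry|^2$, that is,
\begin{equation}\label{eq_leaf}
2\ip{x,Ry-y}\leq(\rho-1)\,|y|^2-(1-\rho^{-1})\,|x|^2\qquad\text{for all }x,y\in L.
\end{equation}

We may assume that $m:=\|R-\id\|>0$. Let $E$ be the eigenspace of
\[
(R-\id)^{T}(R-\id)=2\id-R-R^{-1}
\]
for the eigenvalue $m^2$. It is invariant under $R$. Choose $y\in L\cap E$ of least norm, and let $x$ be the point of $L$ on the ray from the origin through $Ry-y$. Then $x\in E$, so $|x|\geq|y|$, and $\ip{x,Ry-y}=m|x||y|$. Now \eqref{eq_leaf} gives
\[
2m\,|y|^2\leq(\rho-2+\rho^{-1})\,|y|^2,
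\]
which is the asserted bound. For any rotation $R\neq\id$, it fails when $\rho$ is close to $1$.
\end{proof}

\begin{remark*}
For $R=\id$, every $\rho>1$ is realized by a product of a round circle and a round sphere in $\Sp^{n+1}$. If $\det R=-1$, then $\|R-\id\|=2$, and an immersion requires $\rho\geq3+2\sqrt2$. We do not know whether the bound is sharp, and we have not determined exactly which classical Schottky manifolds occur.
\end{remark*}

\end{document}
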